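\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{Teo}{Theorem}[section]
\newtheorem{lemma}[Teo]{Lemma}
\newtheorem{prop}[Teo]{Proposition}
\newtheorem{Cor}[Teo]{Corollary}
\newtheorem{Q}{Question}
\theoremstyle{definition}
\newtheorem{Def}[Teo]{Definition}
\numberwithin{equation}{section}

\title[Irregular stationary maps from the plane to the plane]{Irregular stationary points of polyconvex energies\\ from the plane to the plane}
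\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
De Lellis, De Philippis, Kirchheim and Tione proved that the differential inclusion describing the stationary points of a strictly polyconvex energy contains no $T_N'$ configuration. They asked whether its hull is trivial and whether its solutions are compact and partially regular. We answer these questions negatively in the lowest possible dimensions. There is a smooth uniformly convex function $g$ such that $\int g(Du,\det Du)$ has Lipschitz stationary points $u:\R^2\supset\Omega\to\R^2$ which are nowhere $C^1$. The phenomenon is stable under perturbations of the integrand. Consequently partial regularity fails whenever domain and target have dimension at least two, and Allard's theorem fails for two-dimensional varifolds in $\R^4$ which are stationary for a smooth elliptic integrand.
\end{abstract}

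\maketitle

\section{Introduction}

Given a bounded open set $\Omega\subset\R^m$ and $f\in C^1(\R^{n\times m})$, consider the energy
\[
\mathbb E(u)=\int_\Omega f(Du)\,dx,\qquad u:\Omega\to\R^n .
\]
The integrand is strictly (resp.\ uniformly) polyconvex if $f(X)$ is a strictly (resp.\ uniformly) convex function of the minors of $X$.

\begin{Def}
A Lipschitz map $u$ is \emph{stationary} for $f$ if it is critical for both outer and inner variations, that is, if in the sense of distributions
\begin{equation}\label{e:stat}
\dv Df(Du)=0,\qquad \dv\big(Du^TDf(Du)-f(Du)\id\big)=0 .
\end{equation}
\end{Def}

Following \cite{DDKT}, we regard \eqref{e:stat} as the inclusion
\begin{equation}\label{e:incl}
\curl X=0,\quad \dv Y=0,\quad \dv Z=0,\qquad (X,Y,Z)\in K_f\ \text{ a.e.},
\end{equation}
where $K_f=\{(X,Df(X),X^TDf(X)-f(X)\id):X\in\R^{n\times m}\}$. Its wave cone $\Lambda_{dc}$ is the union over $\xi\neq0$ of the linear spaces
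\[
\Pi_\xi=\{(X,Y,Z):X\in\R^n\otimes\xi,\ Y\xi=0,\ Z\xi=0\}.
\]
For a compact set $K$, the hull $K^{dc}$ consists of the points which cannot be separated from $K$ by a function that is convex in the directions of $\Lambda_{dc}$. When $m=2$ this is the rank-one convex hull, up to a linear change of variables.

Minimizers of smooth strongly quasiconvex energies are partially regular by Evans' theorem \cite{Ev}. The first equation in \eqref{e:stat}, taken alone, gives no such regularity. Nowhere $C^1$ Lipschitz solutions with $m=n=2$ were found by M\"uller and \v Sver\'ak \cite{MS} for a quasiconvex integrand, and by Sz\'ekelyhidi \cite{Sz} for a polyconvex one. Both constructions start from a $T_N$ configuration. The counterpart for \eqref{e:incl} is called a $T_N'$ configuration, and the main theorem of \cite{DDKT} states that $K_f$ contains none if $f$ is strictly polyconvex. This led its authors to ask whether stationary points are partially regular, whether \eqref{e:incl} is compact, and whether $(K_f\cap\overline B_R)^{dc}=K_f\cap\overline B_R$; see Questions 3, 7, 8 and 9 in the arXiv version of \cite{DDKT}.

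Hirsch and Tione \cite{HT} extended the nonexistence theorem to graphs with multiplicity and nonnegative integrands. They also built degenerate stationary points with multiplicity when the sign condition is dropped. Regularity theorems are known under further assumptions on the integrand: closeness to the area \cite{Ti}, quantitative forms of the atomic condition \cite{DRT,DFT}, or conformal invariance and frame indifference \cite{GT1}. In the other direction, compactness is known to fail for targets of high dimension (see the account in \cite[Section 1.1]{GT1}, which refers to M\"uller and to \v Sver\'ak), and Guerra and Tione \cite{GT2} found a Lipschitz, non-$C^1$ minimizer $\R^2\to\R^6$ of a smooth strongly polyconvex energy.

We settle the questions above in the case $m=n=2$, from which all higher dimensions follow. We say that $f\in C^2$ is \emph{Legendre--Hadamard} if $D^2f(X)(a\otimes\xi,a\otimes\xi)>0$ for all $X$ and all $a,\xi\ne0$. Every uniformly polyconvex $C^2$ function has this property.

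\begin{Teo}\label{t:main}
Let $m=n=2$. There are a uniformly convex function $g\in C^\infty(\R^5)$, a ball $D\subset\R^{2\times2}$, a nonempty open set $U\subset(\R^{2\times2})^3$ and $\eps_0>0$ with the following property. Let $f$ be the function $f_0(X)=g(X,\det X)$ or, more generally, any Legendre--Hadamard function with $\|f-f_0\|_{C^1(D)}<\eps_0$. Then:
\begin{itemize}
\item[(i)] $U\cap K_f=\emptyset$, and $U\subset(K_f\cap\overline B_R)^{dc}$ for all large $R$.
\item[(ii)] On every bounded open $\Omega\subset\R^2$ there is a Lipschitz map $u:\Omega\to\R^2$ which is stationary for $f$ and nowhere $C^1$. In fact the essential oscillation of $Du$ on nonempty open subsets of $\Omega$ is bounded below by a positive constant.
\item[(iii)] Every constant $W\in U$ is the weak$^*$ limit of a bounded sequence of solutions of \eqref{e:incl} given by such maps. In particular \eqref{e:incl} is not compact.
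\end{itemize}
\end{Teo}

\begin{Cor}\label{c:dim}
For all $m,n\ge2$ there is a smooth uniformly polyconvex integrand on $\R^{n\times m}$ which has a nowhere $C^1$ Lipschitz stationary point.
\end{Cor}

This range of dimensions is optimal. If $\min\{m,n\}=1$, the integrand is uniformly convex and Lipschitz critical points are smooth. We also get a negative answer to \cite[Question 1]{DDKT}, on the validity of Allard's theorem \cite{All} for elliptic integrands, for surfaces in $\R^4$.

\begin{Cor}\label{c:var}
There is a smooth uniformly convex norm $\Psi$ on $\Lambda_2\R^4$ and a two-dimensional Lipschitz graph in $\Omega\times\R^2$ which, with multiplicity one, is a stationary varifold for $\Psi$ and is not a $C^1$ submanifold near any of its points.
\end{Cor}

There is no conflict with \cite{DDKT}: our laminates branch, while a $T_N'$ configuration is a single chain. In fact the obstruction to such chains does not depend on polyconvexity.

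\begin{prop}\label{p:TN}
If $f\in C^1(\R^{n\times m})$ is strictly rank-one convex, then no subset of $K_f$ induces a $T_N'$ configuration.
\end{prop}

The proof of Theorem \ref{t:main} has three parts.

\smallskip
\noindent(a) We show that it suffices to find an open set $U$ such that every point of $\overline U$ splits, in finitely many steps, into points of $U$ and points of $K_f$, the latter carrying positive mass.

\smallskip
\noindent(b) We consider an explicit maximum of finitely many null Lagrangians, whose inclusion set has many connections along $\Lambda_{dc}$. Moving by small amounts along these connections gives a control system, and $U$ is a piece of its reachable set.

\smallskip
\noindent(c) We then remove the connections one after the other, at smaller and smaller scales, keeping $U$ fixed. In the end the points of $K_f$ that are used satisfy the inequalities needed for interpolation by a uniformly polyconvex function.

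\smallskip
The convex integration scheme in (a) is that of \cite{MS}. Prescribing first order data and interpolating afterwards is the strategy of \cite{Sz}, see also \cite[Section 4]{DDKT}.

Section \ref{s:jets} fixes the notation and proves Proposition \ref{p:TN}. Section \ref{s:crit} contains part (a). Section \ref{s:local} provides two local constructions, and Section \ref{s:conf} describes the degenerate configuration. Theorem \ref{t:main} is proved in Section \ref{s:proof} and the corollaries in Section \ref{s:cor}. Section \ref{s:q} lists two questions.

\section{States, jets and connections}\label{s:jets}

Unless stated otherwise $m=n=2$. We write $\xi^\perp$ for the counterclockwise rotation of $\xi$ by a right angle, and $\cof X$ for the gradient of $\det$ at $X$. Thus $\cof(a\otimes\xi)=a^\perp\otimes\xi^\perp$.

A \emph{state} is a triple $W=(X_W,Y_W,Z_W)\in(\R^{2\times2})^3$. Two states are \emph{connected in direction $\xi$} if their difference lies in $\Pi_\xi$. We will often use that
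\begin{equation}\label{e:compl}
\Pi_\xi\oplus\Pi_\eta=(\R^{2\times2})^3\qquad\text{if $\xi$ and $\eta$ are not parallel.}
\end{equation}
For $W=(X,Y,Z)$ set
\[
c(W)=\tfrac12\big(\langle X,Y\rangle-\tr Z\big),\qquad S(W)=Z-X^TY+c(W)\id .
\]
The matrix $S$ is trace-free, and $(X,Y,S,c)$ are global coordinates on the space of states. A \emph{jet} is a state with $S=0$, and we denote it by $[X,Y,c]$. For a function $\varphi$ we put $j_\varphi(X)=[X,D\varphi(X),\varphi(X)]$, so that $K_f=j_f(\R^{2\times2})$.

A \emph{null Lagrangian} $\omega$ is an affine function of $T(X):=(X,\det X)$. We associate to it
\[
e_\omega(W)=c(W)-\omega(X_W),\qquad y_\omega(W)=Y_W-D\omega(X_W).
\]

\begin{lemma}\label{l:conn}
Let $\omega$ be a null Lagrangian, let $W,W'$ be states, and put $\Delta X=X_{W'}-X_W$, $\Delta Y=Y_{W'}-Y_W$. Then $W'-W\in\Pi_\xi$ if and only if $\Delta X\xi^\perp=0$, $\Delta Y\xi=0$ and
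\begin{equation}\label{e:conn}
\big(S(W')-S(W)\big)\xi=\big(e_\omega(W')-e_\omega(W)-\langle y_\omega(W),\Delta X\rangle\big)\,\xi .
\end{equation}
In this case $e_\omega$ and $y_\omega$ are affine on the line through $W$ and $W'$, and
\begin{equation}\label{e:S}
S\big((1-t)W+tW'\big)=(1-t)S(W)+tS(W')+t(1-t)\,\Delta X^T\Delta Y .
\end{equation}
\end{lemma}

\begin{proof}
Suppose $\Delta X=a\otimes\xi$ and $\Delta Y\xi=0$. Then
\[
(X_{W'}^TY_{W'}-X_W^TY_W)\xi=\Delta X^TY_W\xi=\langle Y_W,\Delta X\rangle\xi,
\]
and $\omega(X_{W'})-\omega(X_W)=\langle D\omega(X_W),\Delta X\rangle$. So \eqref{e:conn} is equivalent to $(Z_{W'}-Z_W)\xi=0$. Since $\langle\Delta X,\Delta Y\rangle=0$, the function $c$ is affine along the line. The remaining claims follow by expanding $X^TY$.
\end{proof}

In the coordinates $(X,Y,S,c)$, both a translation of $X$ and the map $W\mapsto(X,y_\omega,S,e_\omega)$ are affine bijections of the space of states. They preserve jets, connections, and the matrix $\Delta X^T\Delta Y$ of a connected pair. We use them to normalize, as with the gauge invariance of \cite[Section 5.1]{DDKT}.

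\begin{Def}
A \emph{marked jet} is a jet $A$ together with a number $d_A$. It determines the null Lagrangian
\[
\omega_A(X)=c(A)+\langle Y_A,X-X_A\rangle+d_A\det(X-X_A),
\]
and we write $e_A=e_{\omega_A}$, $y_A=y_{\omega_A}$. A family of marked jets is \emph{separated} if $e_A(A')>0$ for every ordered pair of distinct members.
\end{Def}

By \eqref{e:conn}, connected marked jets satisfy $e_A(A')=e_{A'}(A)=0$.

\subsection{Proof of Proposition \ref{p:TN}}
With $\frac1m$ in place of $\frac12$ in the definition of $c$, and with the condition $\Delta X\in\R^n\otimes\xi$, Lemma \ref{l:conn} holds for $\omega=0$ in all dimensions. A $T_N'$ configuration consists of $N\ge2$ distinct points $A_i=j_f(X_i)$, states $P_i$ with $P_i-A_i\in\Pi_{\xi_i}$, and numbers $t_i\in(0,1)$ such that $P_{i+1}=(1-t_i)P_i+t_iA_i$, with indices modulo $N$. By \eqref{e:conn} and \eqref{e:S},
\[
S(P_i)\xi_i=\nu_i\xi_i,\qquad S(P_{i+1})=(1-t_i)\big(S(P_i)+\xi_i\otimes b_i\big),
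\]
where $b_i\cdot\xi_i=0$ and $\nu_i=c(P_i)-f(X_i)-\langle Df(X_i),X_{P_i}-X_i\rangle$. Adding $\xi_i\otimes b_i$ changes neither the action of $S(P_i)$ on $\R\xi_i$ nor that on $\R^m/\R\xi_i$. Hence each step multiplies the spectrum by $1-t_i$. Going around the cycle we find $\nu_i=0$ for all $i$.

By rank-one convexity the numbers $h_i=c(P_i)-f(X_{P_i})$ satisfy $h_{i+1}\ge(1-t_i)h_i$, so they are nonnegative. Strict rank-one convexity and $\nu_i=0$ now force $X_{P_i}=X_i$. Then all $X_{P_i}$ coincide, and so do all $A_i$, a contradiction.\qed

\section{A criterion for the existence of irregular solutions}\label{s:crit}

\begin{Def}\label{d:gen}
Let $K$ and $U$ be sets of states. The states \emph{generated by $(K,U)$}, and their \emph{masses}, are obtained by finitely many applications of the following rules.
\begin{itemize}
\item[(G0)] Every $W\in U$ is generated with mass $0$.
\item[(G1)] If $W_0,W_1$ are connected and generated with masses $\kappa_0,\kappa_1$, and $t\in(0,1)$, then $(1-t)W_0+tW_1$ is generated with mass $(1-t)\kappa_0+t\kappa_1$.
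\item[(G2)] If $A\in K$ is connected to a state $W_1$ generated with mass $\kappa_1$, and $t\in(0,1)$, then $(1-t)A+tW_1$ is generated with mass $1-t+t\kappa_1$.
\end{itemize}
\end{Def}

In the next two statements $D\subset\R^{2\times2}$ is bounded and open, $f_0\in C^2$ is Legendre--Hadamard, and $U$ is a nonempty bounded open set of states.

\begin{lemma}\label{l:open}
Let $W$ be generated by $(j_{f_0}(D),U)$ with mass $\kappa$. If $|W'-W|$ and $\|f-f_0\|_{C^1(D)}$ are small enough, then $W'$ is generated by $(j_f(D),U)$ with mass $\kappa$.
\end{lemma}

\begin{prop}\label{p:crit}
Assume that $S\neq0$ on $\overline U$, and that every point of $\overline U$ is generated by $(j_{f_0}(D),U)$ with positive mass. Then there is $\eps_0>0$ such that conclusions {\rm(i)--(iii)} of Theorem \ref{t:main} hold for every Legendre--Hadamard $f$ with $\|f-f_0\|_{C^1(D)}<\eps_0$.
\end{prop}

\subsection{Proof of Lemma \ref{l:open}}
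We argue by induction on the number of rules applied. Rule (G0) is clear, and for (G1) we translate $W_0$ and $W_1$ by $W'-W$. So let $W=(1-t)A+tW_1$ as in (G2), with $W_1-A\in\Pi_\xi$. Normalize so that $A=0$. The linear map $\pi(X,Y,Z)=(X\xi^\perp,Y\xi,Z\xi)\in\R^6$ has kernel $\Pi_\xi$.

We claim that, for every $r>0$, the origin is interior to the convex hull of $\pi(j_{f_0}(B_r))$. Otherwise there is $(v_1,v_2,v_3)\ne0$ such that
\[
v_1\cdot X\xi^\perp+v_2\cdot Df_0(X)\xi+Xv_3\cdot Df_0(X)\xi-f_0(X)\,v_3\cdot\xi\le0\qquad\text{for }|X|<r .
\]
Let $\mathsf Q=D^2f_0(0)$. The linear term $v_1\cdot X\xi^\perp+\mathsf Q(X,v_2\otimes\xi)$ vanishes identically. Taking $X=v_2\otimes\xi$ gives $v_2=0$, and then $v_1=0$. So $v_3\neq 0$, and the quadratic term gives
\[
\mathsf Q(X,Xv_3\otimes\xi)-\tfrac12(v_3\cdot\xi)\,\mathsf Q(X,X)\le0\qquad\text{for all }X .
\]
The choices $X=a\otimes\xi$ and $X=a\otimes v_3^\perp$, with $a\ne0$, show that $v_3\cdot\xi=0$. But then the inequality fails for $X=a\otimes(\xi+sv_3)$ with small $s>0$. This proves the claim.

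Fix a small $r$ and finitely many $X_i\in B_r$ such that $0$ is interior to the convex hull of the points $\pi(j_{f_0}(X_i))$. Put $A_i=j_f(X_i)$. If $W'$ and $f$ are close enough to $W$ and $f_0$, then $\pi(W')=\sum\lambda_i\pi(A_i)$ is a convex combination. By \eqref{e:compl} there is a unique point $W^i\in(W'+\Pi_{\xi^\perp})\cap(A_i+\Pi_\xi)$, and $W'=\sum\lambda_iW^i$. Write $W^i=(1-t)A_i+tW_1^i$. The state $W_1^i$ is connected to $A_i$, and it is as close to $W_1$ as we wish if $r$, $|W'-W|$ and $\|f-f_0\|_{C^1(D)}$ are small. By induction and (G2), each $W^i$ is generated with mass $\kappa$. All $W^i$ lie in one coset of $\Pi_{\xi^\perp}$, so repeated use of (G1) concludes the proof.\qed

\subsection{Proof of Proposition \ref{p:crit}}
By Lemma \ref{l:open} and compactness there are $\eps_0,\kappa>0$ such that, if $\|f-f_0\|_{C^1(D)}<\eps_0$, every point of $U$ is generated by $(j_f(D),U)$ with mass at least $\kappa$. Put $K=j_f(\overline D)$. If $F$ is convex along $\Lambda_{dc}$ and $F\le0$ on $K$, then $M=\sup_UF$ is finite and satisfies $M\le(1-\kappa)\max\{M,0\}$. Hence $M\le0$. Since $S=0$ on $K_f$, this proves (i).

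Let $\mathcal G$ be the set of states generated by $(j_f(D),U)$. It is bounded, and it is open by Lemma \ref{l:open} applied to $f$. Let $\mathsf J$ be the rotation by a right angle, and identify $(X,Y,Z)$ with the $6\times2$ matrix with blocks $X,Y\mathsf J,Z\mathsf J$. Connections become rank-one connections, and gradients of maps $w:\Omega\to\R^6$ solve the differential constraints in \eqref{e:incl}. We claim:
\begin{itemize}
\item[$(*)$] For every $W\in\mathcal G$ and $\eps>0$ there is a laminate of finite order with barycenter $W$ which is supported in $\mathcal G$, has an atom in $U$, and for which the integral of $\dist(\cdot,K)$ is less than $\eps$.
\end{itemize}
Indeed, a derivation of $W$ is a laminate of finite order supported in $K\cup U$, with positive weight on $U$. Splitting the leaves in $U$ again, finitely many times, makes their total weight as small as we wish. Finally, in each use of (G2) we replace $A$ by $A+s(W_1-A)\in\mathcal G$ with $s>0$ small, which changes the weights only slightly.

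We use the following fact \cite[Lemma 3.2]{MS}. Let $\sum\lambda_i\delta_{W_i}$ be a laminate of finite order with barycenter $W$, and let $\eps>0$ be small. On any bounded open set, an affine map with gradient $W$ can be uniformly approximated by piecewise affine Lipschitz maps with the same boundary values, whose gradient is $\eps$-close to $W_i$ on a fraction $\lambda_i$ of the set, for each $i$. Here countably many open pieces are allowed, covering the set up to measure zero.

Let $W\in U$ and $w_0(x)=Wx$. Given a piecewise affine $w_k$ with $Dw_k\in\mathcal G$ a.e., subdivide its pieces so that they have diameter less than $2^{-k}$, and apply $(*)$ and the fact above on each of them. We obtain a piecewise affine $w_{k+1}$, as close to $w_k$ as we wish, such that:
\begin{itemize}
\item $Dw_{k+1}\in\mathcal G$ a.e.\ and $\int_\Omega\dist(Dw_{k+1},K)\le2^{-k}$;
\item $w_{k+1}=w_k$ outside the union of the pieces of $w_k$;
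\item each piece of $w_k$ contains a piece of $w_{k+1}$ on which $Dw_{k+1}\in U$.
\end{itemize}
Extend all maps by $w_0$ outside $\Omega$. As in \cite[Theorem 3.2]{MS}, choose mollifiers $\varrho_k$ at scales $r_k\to0$ with $\|Dw_k*\varrho_k-Dw_k\|_{L^1(\Omega)}\le2^{-k}$. Take the later increments so small that the uniform limit $w$ satisfies $\|w-w_k\|_\infty\le2^{-k}r_k$. Then $(Dw-Dw_k)*\varrho_k\to0$ uniformly, so $Dw_k\to Dw$ in $L^1$ and $Dw\in K$ a.e. The first two components of $w$ therefore form a stationary map $u$, and $Dw=j_f(Du)$.

Every ball in $\Omega$ contains a piece of some $w_k$ on which $Dw_k\in U$. Since $w=w_k$ on the boundary of this piece, the average of $j_f(Du)$ over it lies in $U$. If the essential oscillation of $Du$ on the ball were small, this average would be close to a point of $K$. As $\dist(U,K)>0$, we get (ii). Since $\|w-w_0\|_\infty$ can be taken arbitrarily small, (iii) follows too.\qed

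\section{Two local constructions}\label{s:local}

The first lemma starts from two consecutive connections between jets $J$, $B_0$, $H_0$. It shows that every state near $J$ is connected to a point on the line through $H_0$ and a suitable jet near $B_0$.

\begin{lemma}\label{l:flat}
Let $J,B_0,H_0$ be jets with $B_0-J\in\Pi_\xi$ and $H_0-B_0\in\Pi_\eta$, where $\xi,\eta$ are nonparallel unit vectors. Let $\omega$ be the affine function with $j_\omega(X_J)=J$. Assume that $e_\omega(H_0)=0$, $\det(X_{H_0}-X_J)\ne0$, $Y_{B_0}\ne Y_J$ and
\[
(X_{H_0}-X_{B_0})^T(Y_{H_0}-Y_{B_0})=-\psi\,\eta\otimes\eta^\perp,\qquad\psi\ne0 .
\]
For all states $W$ near $J$, and $H$ near $H_0$ with $S(H)\eta\in\R\eta$, there are a jet $B\in H+\Pi_\eta$, a number $\rho$ and a unit vector $\xi'$ such that
\[
\widehat W:=(1-\rho)B+\rho H\in W+\Pi_{\xi'} .
\]
They depend smoothly on $(W,H)$ and equal $B_0,0,\xi$ at $(J,H_0)$. Define
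\begin{equation}\label{e:sigma}
\sigma(Y,S)=\langle Y,X_{B_0}-X_J\rangle-\frac{\eta^\perp\cdot S\xi}{\eta^\perp\cdot\xi}.
\end{equation}
If $H=H_0$, then, for any mark on $B$,
\begin{align}
\rho&=\frac{\xi^\perp\cdot S(W)\xi}{\psi\,(\xi^\perp\cdot\eta)^2}+O(|W-J|^2),\label{e:rho}\\
(1-\rho)e_\omega(B)=e_\omega(\widehat W)&=e_\omega(W)+\sigma\big(y_\omega(W),S(W)\big)+O(|W-J|^2),\label{e:eJB}\\
e_B(W)&=\rho\,\langle y_B(H_0),X_W-X_{\widehat W}\rangle+\frac{\eta^\perp\cdot S(W)\xi'}{\eta^\perp\cdot\xi'}.\label{e:eBJ}
\end{align}
\end{lemma}

The second lemma removes a connection between two jets, provided one of them is connected to an open set.

\begin{lemma}\label{l:exit}
Let $H,V$ be marked jets with $V-H\in\Pi_\xi$ and $(X_V-X_H)^T(Y_V-Y_H)\ne0$. Let $U$ be an open set which meets $V+\Pi_\zeta$, where $\zeta$ is not parallel to $\xi$. For every $\eps>0$ there are marked jets $V_+,V_-$ and a continuous map $F$, defined on a neighborhood of $H$, such that:
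\begin{itemize}
\item[(a)] $|V_\pm-V|$, $|d_{V_\pm}-d_V|$ and $|F(H)-V|$ are less than $\eps$;
\item[(b)] the family $\{H,V_+,V_-\}$ is separated;
\item[(c)] $F(W)\in W+\Pi_\xi$, and $F(W)$ is generated by $(\{V_+,V_-\},U)$.
\end{itemize}
\end{lemma}

\subsection{Proof of Lemma \ref{l:flat}}
Normalize so that $J=0$ and $\omega=0$. For $(\xi',\rho)$ near $(\xi,0)$, let $\widehat W$ be the intersection point of $W+\Pi_{\xi'}$ and $H+\Pi_\eta$, and let $B=(\widehat W-\rho H)/(1-\rho)$. By \eqref{e:conn}, $S(B)\eta\in\R\eta$. Since $S(B)$ is trace-free, $B$ is a jet if and only if
\begin{equation}\label{e:two}
\eta\cdot S(B)\eta=0,\qquad \eta\cdot S(B)\eta^\perp=0 .
\end{equation}
We solve \eqref{e:two} for $(\xi',\rho)$ by the implicit function theorem, computing the Jacobian at $(W,H)=(J,H_0)$. For $\xi'=\xi$, formula \eqref{e:S} gives $\partial_\rho S(B)=\psi\,\eta\otimes\eta^\perp$ at $\rho=0$. So it is enough to show that $\nu=\eta\cdot S(\widehat W)\eta$ has nonzero derivative with respect to $\xi'$.

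The connection with $J$ gives $S(\widehat W)\xi'=c(\widehat W)\xi'$, hence $\nu=-c(\widehat W)$. The connection with $H_0$ gives $\nu=c(\widehat W)+\langle Y_{H_0},X_{H_0}-X_{\widehat W}\rangle$. Moreover $X_{H_0}-X_{\widehat W}=a\otimes\eta$ with $a=X_{H_0}\xi'^\perp/(\eta\cdot\xi'^\perp)$. Therefore
\[
2\nu=\frac{\xi'^\perp\cdot X_{H_0}^TY_{H_0}\eta}{\xi'^\perp\cdot\eta}.
\]
Now $X_{H_0}$ is invertible, and $Y_{H_0}\eta=Y_{B_0}\eta\ne0$ because $Y_{B_0}\neq 0$ and $Y_{B_0}\xi=0$. The numerator is thus a nonzero linear form in $\xi'$, and its zero $\xi'=\xi$ on the unit circle is simple.

Let $H=H_0$. By \eqref{e:S}, $S(\widehat W)=\rho(1-\rho)(X_{H_0}-X_B)^T(Y_{H_0}-Y_B)$, whose range lies in $\R\eta$. Apply \eqref{e:conn} to the pair $W,\widehat W$. The scalar product with $\xi'^\perp$ gives \eqref{e:rho}, and the one with $\eta^\perp$ gives \eqref{e:eJB}. Finally $e_B(\widehat W)=0$ and $y_B(\widehat W)=\rho\,y_B(H_0)$. So \eqref{e:conn} for the pair $\widehat W,W$ and the null Lagrangian $\omega_B$, multiplied by $\eta^\perp$, gives \eqref{e:eBJ}.\qed

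\subsection{Proof of Lemma \ref{l:exit}}
Normalize so that $V=0$, $\omega_V=0$ and $|\xi|=1$. Then
\[
X_H=a\otimes\xi,\qquad\omega_H(X)=b\cdot X\xi^\perp+d_H\det X,\qquad a\cdot b\ne0 .
\]
Let $a'$ be a unit vector orthogonal to $b$. Choose $C\in U\cap\Pi_\zeta$ with $\xi^\perp\cdot Z_C\xi\ne0$. This is possible because $U$ is open and $\zeta$ is not parallel to $\xi$.

For small $\beta\ne0$, $r>0$ and $\rho>0$ put $\eta=\xi+\beta\xi^\perp$ and $z=Z_C\xi+\rho X_C^TY_C\xi$, and let
\[
X_0=r\,a'\otimes\eta,\qquad Y_0=\frac{\rho\,z\cdot\xi^\perp}{r\beta^2}\,a'\otimes\eta^\perp,\qquad c_0=\rho\Big(z\cdot\xi-\frac{z\cdot\xi^\perp}\beta\Big),
\]
\[
V_\pm=\big[\pm X_0-\rho X_C,\ \pm Y_0-\rho Y_C,\ c_0\mp\rho\langle Y_C,X_0\rangle\big].
\]
By \eqref{e:conn}, $V_+-V_-\in\Pi_\eta$. Moreover
\begin{equation}\label{e:mid}
\tfrac12(V_++V_-)+\rho C=\big(0,\,0,\,X_0^TY_0-c_0\id+\rho Z_C+\rho^2X_C^TY_C\big)\in\Pi_\xi=H+\Pi_\xi,
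\end{equation}
because $X_0^TY_0\xi=-\rho\beta^{-1}(z\cdot\xi^\perp)\eta=c_0\xi-\rho z$.

Since $\omega_H(\pm X_0)=0$, we have $|e_H(V_\pm)-c_0|\le M\rho$, with $M$ independent of the three parameters. Fix $\beta$, of the appropriate sign, so that $c_0>M\rho$ for all small $\rho$. Then $e_H(V_\pm)>0$. Next fix a small $r$. As $\rho\to0$,
\[
e_{V_\pm}(H)\longrightarrow-d_{V_\pm}\det(a\otimes\xi\mp r\,a'\otimes\eta).
\]
Both determinants are nonzero, because $a'$ is not parallel to $a$ and $\eta$ is not parallel to $\xi$. We choose small marks $d_{V_\pm}$ making these limits positive, and then fix a small $\rho$. We may assume $V_\pm+C\in U$. At this point (b) holds, except that $e_{V_\pm}(V_\mp)=0$.

Now add to $\omega_{V_\pm}$ the tangent affine function of $\delta|X|^2$ at $X_{V_\pm}$, and change the jets accordingly. For small $\delta>0$ this gives (b). By \eqref{e:compl}, for every $W$ there are unique $C_\pm\in\Pi_\zeta$ with
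\[
(V_++\rho C_+)-(V_-+\rho C_-)\in\Pi_\eta,\qquad F(W):=\tfrac12\sum_\pm(V_\pm+\rho C_\pm)\in W+\Pi_\xi .
\]
They depend continuously on $(W,\delta)$, and by \eqref{e:mid} they equal $C$ at $(H,0)$. So $V_\pm+C_\pm\in U$ for small $\delta$ and $W$ near $H$, and (G2) and (G1) give (c). Property (a) holds if $r$, the marks, $\rho$ and $\delta$ are small.\qed

\section{A degenerate configuration}\label{s:conf}

We identify $\R^2$ with $\C$, and a matrix $X$ with the pair $(z_+,z_-)\in\C^2$ for which $Xx=z_+x+z_-\bar x$. Then
\[
\det X=|z_+|^2-|z_-|^2,\quad \cof X=(z_+,-z_-),\quad |X|^2=2|z_+|^2+2|z_-|^2,\quad 2\,a\otimes\xi=(a\bar\xi,a\xi).
\]

\subsection{The jets}
Let $\mathcal P=\{1,i,-1,-i\}$, and let $\mathcal Q$ be the set of $72$nd roots of unity. Split $\mathcal Q$ into $24$ equilateral triangles, and label these bijectively by $\mathcal P\times\{\frac13,\frac12,\frac23\}\times\{\pm\frac16\}$. Each $q\in\mathcal Q$ inherits a label $(p_q,\ell_q,\lambda_q)$. The two elements $-p_q$ and $-ip_q^3$ of $\mathcal P\setminus\{p_q\}$ are called the \emph{exits} of $q$. For $p\in\mathcal P$ let
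\[
\mathcal Q_p=\{q:p_q=p\},\qquad\mathcal E_p=\{q:p\text{ is an exit of }q\}.
\]
These two sets are disjoint, and $\mathcal E_p\supset\mathcal Q_{-p}$.

Let $\alpha>0$ be small, and write $e^{i\alpha}-\ell_q=r_qe^{i\gamma_q}$ with $r_q>0$ and $\gamma_q>0$ small. We drop the index from $\ell,\lambda,r$ when no confusion arises. Define
\begin{align*}
\omega_p(X)&=2\re(\bar pz_+),& X_p&=(pe^{ip^2\alpha},0),\\
\omega^q(X)&=\ell+\ell^{-1}\big(|z_+|^2-|z_--rq|^2\big),& X^q&=(0,(r+\ell)q).
\end{align*}
For every pair $(p,q)\in\mathcal P\times\mathcal Q$,
\begin{equation}\label{e:wall}
\omega^q(X)-\omega_p(X)=\ell^{-1}\det(X-L),\qquad L=(\ell p,rq).
\end{equation}
Given such a pair, put $\gamma=p^2\gamma_q$, choose $\xi_0$ with $\xi_0^2=-q\bar p$, and let
\[
a_0=p\xi_0,\qquad a_1=e^{i\gamma/2}a_0,\qquad\xi_1=e^{-i\gamma/2}\xi_0 .
\]
Then
\[
X_p=L+2r\,a_1\otimes\xi_1,\qquad X^q=L-2\ell\,a_0\otimes\xi_0 .
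\]
We introduce the jets
\begin{align*}
J_p&=j_{\omega_p}(X_p),& B_q&=j_{\omega^q}(L+2\lambda\,a_0\otimes\xi_1)\quad\text{with }p=p_q,\\
H_q&=j_{\omega^q}(X^q),& V_{pq}&=j_{\omega_p}(L+\tfrac13a_1\otimes\xi_0)\quad\text{for each exit $p$ of $q$}.
\end{align*}
By \eqref{e:conn} and \eqref{e:wall} we have the following connections. All directions are normalized to length one.
\begin{itemize}
\item For $p=p_q$, the jet $B_q$ is connected to $J_p$ in direction $\xi_q:=\xi_1$, and to $H_q$ in the direction $\eta_q$ of $\ell\xi_0+\lambda\xi_1$.
\item For an exit $p$ of $q$, the jet $V_{pq}$ is connected to $H_q$ in direction $\xi_0$, and to $J_p$ in the direction $\zeta_{pq}$ of $r\xi_1-\frac16\xi_0$.
\end{itemize}
In both cases the two directions are not parallel, and they tend to $\xi_0$ as $\alpha\to0$. Note also that
\begin{equation}\label{e:tie}
e_{\omega_p}(H_q)=0,\qquad \det(X_p-X^q)=1-(r+\ell)^2<0\qquad\text{for all }p,q .
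\end{equation}

For $q\in\mathcal Q_p$, let $C_q=(\Delta X,\Delta Y,\Delta X^T\Delta Y)$, where the differences are those of $B_q-J_p$. Explicitly,
\begin{equation}\label{e:Cq}
C_q=\Big(2(\lambda a_0-ra_1)\otimes\xi_q,\ \ \frac{2\lambda}\ell\,a_0^\perp\otimes\xi_q^\perp,\ \ -\frac{4\lambda r}\ell\sin\frac\gamma2\;\xi_q\otimes\xi_q^\perp\Big).
\end{equation}
This vector lies in the $11$-dimensional space of triples $(X,Y,S)$ with $\tr S=0$. Let $\sigma_q$ be the linear form \eqref{e:sigma} for $J_p,B_q,\xi_q,\eta_q$, regarded also as a function of $(X,Y,S)$. Consider the open convex cone
\[
\mathcal N_p=\{(Y,S):\ \sigma_q(Y,S)>0\text{ and }\xi_q^\perp\cdot S\xi_q>0\text{ for all }q\in\mathcal Q_p\}.
\]

Finally we mark the jets, using a second parameter $\vartheta>0$:
\[
\omega_{J_p}=\omega_{V_{pq}}=\omega_p,\qquad\omega_{B_q}=\omega^q-\vartheta\det(\,\cdot-X_{B_q}),\qquad\omega_{H_q}=\omega^q+\vartheta\det(\,\cdot-X^q).
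\]

\begin{lemma}\label{l:conf}
If first $\alpha$ and then $\vartheta$ are chosen small enough, the following holds.
\begin{itemize}
\item[(a)] For each $p$, the vectors $C_q$ with $q\in\mathcal Q_p$ span the $11$-dimensional space, and their $(Y,S)$-components sum to zero.
\item[(b)] For each $k\in\mathcal E_p$ there is $(Y_k,S_k)\in\mathcal N_p$ with $Y_k\zeta_{pk}=S_k\zeta_{pk}=0$.
\item[(c)] Fix $q$, let $V_1,V_2$ be the two jets $V_{pq}$, and let $\Sigma_i=(X_{V_i}-X^q)^T(Y_{V_i}-Y_{H_q})$. The numbers $\eta_q^\perp\cdot\Sigma_i\eta_q$ are nonzero and have opposite signs. If $\tau_1,\tau_2>0$ and $\nu$ are defined by $\tau_1+\tau_2=1$ and $\sum\tau_i\Sigma_i\eta_q=\nu\eta_q$, then
\[
\sum_i\tau_i\,e_{B_q}(V_i)<\nu<\sum_i\tau_i\,\langle y_{H_q}(V_i),X_{B_q}-X^q\rangle .
\]
\item[(d)] We have $e_A(A')>0$ for all ordered pairs of distinct jets above, except for
\begin{itemize}
\item[(d1)] $A\in\{J_p,V_{pq}\}$, and $A'$ one of $J_p$, $V_{pq'}$, $B_{q'}$ with $q'\in\mathcal Q_p$, or any $H_{q'}$;
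\item[(d2)] the pairs $(B_q,J_{p_q})$, $(B_q,H_q)$, $(H_q,B_q)$ and $(H_q,V_{pq})$.
\end{itemize}
\item[(e)] For $q'\ne q$ we have $\det(X^{q'}-X_{V_{pq}})<0$ and $\det(X_{V_{pq'}}-X_{V_{pq}})<0$. The function $\re(\bar pz_+)-\frac{11}{12}$ is positive at $X_p$ and negative at all $X^q$ and $X_{V_{pq}}$.
\end{itemize}
\end{lemma}

\subsection{The control system}
Fix $p$. On the space $\R^{12}$ of points $P=(X,Y,S,e)$ with $\tr S=0$, define
\[
\Phi_q^t(P)=P+t\big(C_q,\sigma_q(Y,S)\big),\qquad q\in\mathcal Q_p,\ t>0 .
\]
A \emph{path} is a finite sequence of such maps applied to a starting point. It is \emph{admissible} if $(Y,S)\in\mathcal N_p$ at the starting point and after each step.

\begin{lemma}\label{l:control}
To each $k\in\mathcal E_p$ one can assign an index $k'\in\mathcal E_p$, a point $P_k=(X_k,Y_k,S_k,e_k)$ with $(Y_k,S_k)$ as in Lemma \ref{l:conf}{\rm(b)}, a matrix $X_k^*\in X_{k'}+\R^2\otimes\zeta_{pk'}$, and an admissible path
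\[
\text{from}\quad\tfrac12\big(P_{k'}+(X_k^*,0,0,0)\big)\quad\text{to}\quad P_k ,
\]
such that the differential of the endpoint with respect to the times of the path has rank $12$.
\end{lemma}

\subsection{Proof of Lemma \ref{l:conf}}
(a) We have $a_0=pe^{i\gamma/2}\xi_q$ and $a_1=pe^{i\gamma}\xi_q$, and $\gamma,r$ depend only on $p,\ell$. So \eqref{e:Cq} reads $C_q=\mathcal L_{\ell,\lambda}(\xi_q\otimes\xi_q)$, with $\mathcal L_{\ell,\lambda}$ linear. As $q$ runs through a triangle, the matrices $\xi_q\otimes\xi_q$ form a basis of the symmetric matrices, with sum $\frac32\id$. The $(Y,S)$-component of $\mathcal L_{\ell,\lambda}$ is odd in $\lambda$, which proves the second claim.

It also follows that the span of the $C_q$ contains $\mathcal L_{\ell,\lambda}(\xi\otimes\xi)$ for every unit vector $\xi$. Adding the vectors for $\pm\lambda$ and varying $\ell$, we obtain all $(a\otimes\xi,0,0)$. Modulo these, $\mathcal L_{\ell,\lambda}(\xi\otimes\xi)$ is a nonzero multiple of
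\[
\big(0,\ (1+i\tau)\,ip\xi\otimes\xi^\perp,\ -p^2\sin\alpha\,(1+\tau^2)\,\xi\otimes\xi^\perp\big),\qquad\tau=\tan\frac\gamma2,
\]
where we used $r\sin\gamma=p^2\sin\alpha$. The three values of $\ell$ give three distinct values of $\tau$, hence three independent vectors. So the span contains all $(a\otimes\xi,\,b\otimes\xi^\perp,\,s\,\xi\otimes\xi^\perp)$. Since $\xi$ is arbitrary, (a) follows.

\smallskip
(b) Let $\zeta=\zeta_{pk}$, $Y_k=-(p\zeta^\perp)\otimes\zeta^\perp$ and $S_k=-\delta\,\zeta\otimes\zeta^\perp$. Let $q\in\mathcal Q_p$. Since $q\ne k$, the directions $\zeta$ and $\xi_q$ are not parallel in the limit $\alpha=0$. In that limit
\[
\langle Y_k,X_{B_q}-X_p\rangle=2(1-\ell_q-\lambda_q)(\zeta^\perp\cdot\xi_q)^2>0 .
\]
Moreover $\xi_q^\perp\cdot S_k\xi_q=\delta(\zeta^\perp\cdot\xi_q)^2$. So it suffices to take $\alpha$, and then $\delta>0$, small.

\smallskip
(c) For an exit $p$ we have $X_{V_{pq}}-X^q=(\frac13a_1+2\ell a_0)\otimes\xi_0$ and $Y_{V_{pq}}-Y_{H_q}=2a_0^\perp\otimes\xi_0^\perp$. Hence $\Sigma=s\,\xi_0\otimes\xi_0^\perp$, where $s=\frac23\sin(\gamma/2)$ has the sign of $p^2$. If $\phi\in(0,\pi)$ is the angle from $\R\eta_q$ to $\R\xi_0$, then
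\[
\Sigma\eta_q=-s\sin^2\phi\;(\eta_q^\perp+\cot\phi\;\eta_q).
\]
As $\alpha\to0$, the angle $\phi$ tends to $\frac\pi4,\frac\pi2,\frac{3\pi}4$ for $p=-ip_q,-p_q,ip_q$ respectively. By our choice of the exits, one of them has $s>0$, the other has $s<0$, and the first has the larger angle. Therefore $\nu>0$, and $\nu=O(\alpha)$. At $\alpha=\vartheta=0$,
\[
\langle y_{H_q}(V_{pq}),X_{B_q}-X^q\rangle=\Big\langle-\frac{(p,q)}{6\ell},(\ell+\lambda)(p_q,-q)\Big\rangle=\frac{\ell+\lambda}{6\ell}|p-p_q|^2>0 .
\]
This gives the upper bound on $\nu$. The lower bound holds for small $\vartheta$, since $e_{B_q}(V_i)=\vartheta\det(X_{V_i}-X_{B_q})$.

\smallskip
(d), (e) At $\alpha=0$ each of our jets lies over a point $X=(tp,(1-t)q)$ and has $c=2t$. Here $t=1$ for $J_p$, $t=0$ for $H_q$, and $t\in[\frac16,\frac56]$ for $B_q$ (with $p=p_q$) and $V_{pq}$. For such a jet $A'$, and $X'=(t'p',(1-t')q')$,
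\begin{gather*}
e_{\omega_{p'}}(A')=t|p-p'|^2,\qquad e_{\omega^{q'}}(A')=\frac{1-\ell_{q'}}{\ell_{q'}}(1-t)|q-q'|^2,\\
\det(X-X')=tt'|p-p'|^2-(1-t)(1-t')|q-q'|^2 .
\end{gather*}
By continuity we get (e). We also get (d) for all pairs not listed there, apart from $(H_q,J_p)$, $(B_q,V_{pq})$, and $(B_q,J_p)$ with $p\ne p_q$. For these, $e_{\omega^q}(A')=0$ by \eqref{e:wall}. Thus $e_{H_q}(J_p)=-\vartheta\det(X_p-X^q)>0$ by \eqref{e:tie}. In the other two cases $e_{B_q}(A')=\vartheta\det(X_{A'}-X_{B_q})>0$ by the last displayed formula.\qed

\subsection{Proof of Lemma \ref{l:control}}
We first show that there are $q_1,q_2\in\mathcal Q_p$ with
\begin{equation}\label{e:bracket}
\sigma_{q_2}(C_{q_1})\ne\sigma_{q_1}(C_{q_2}).
\end{equation}
Write $(\id,0,0)=\sum a_qC_q$ and $(0,\id,0)=\sum b_qC_q$. By \eqref{e:sigma},
\[
\sum_{q,q'}a_qb_{q'}\sigma_q(C_{q'})=\langle\id,\id\rangle=2,\qquad\sum_{q,q'}a_qb_{q'}\sigma_{q'}(C_q)=0,
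\]
which proves \eqref{e:bracket}.

Fix distinct $k_1,k_2\in\mathcal E_p$. Put $k_1'=k_2$, and $k'=k_1$ for $k\ne k_1$. By Lemma \ref{l:conf}(a), the vector $(Y_k,S_k)-\frac12(Y_{k'},S_{k'})$ is the $(Y,S)$-component of a combination $\sum t_qC_q$ with all $t_q>0$. Let the path run $N$ times through $\mathcal Q_p$, with times $t_q/N$, each time starting with $q_1,q_2$. For large $N$ its $(Y,S)$-component stays close to a segment contained in $\mathcal N_p$. This remains true if we move half of the very first step to just after the second one. The path then begins with $q_1,q_2,q_1$, with times $t_1,t_2,t_3$, where $t_1=t_3$.

The derivatives of the endpoint with respect to the times have $(X,Y,S)$-components $C_q$, and these span. The derivative $\partial_{t_1}-\partial_{t_3}$ has only an $e$-component, equal to $t_2(\sigma_{q_2}(C_{q_1})-\sigma_{q_1}(C_{q_2}))\ne0$. So the rank is $12$.

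The path adds to $X$ and $e$ increments $\Delta_k$ and $\delta_k$ which do not depend on the initial values of $X$ and $e$. It remains to solve
\[
(X_k-\Delta_k-X_{k'})\,\zeta_{pk'}^\perp=0,\qquad e_k=\tfrac12e_{k'}+\delta_k\qquad(k\in\mathcal E_p),
\]
and to set $X_k^*=2(X_k-\Delta_k)-X_{k'}$. The second system is the fixed point equation of a contraction. For the first, take $X_{k_1}=0$, and $X_k=\Delta_k$ for $k\ne k_1,k_2$. The two remaining equations prescribe $X_{k_2}$ on the independent vectors $\zeta_{pk_1}^\perp$ and $\zeta_{pk_2}^\perp$.\qed

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

We construct $g$ and $U$ satisfying the assumptions of Proposition \ref{p:crit}. Fix $\alpha$, $\vartheta$ and the paths of Lemma \ref{l:control}. Objects indexed by $k\in\mathcal E_p$ depend also on $p$; we omit this from the notation.

For each path, freeze all but $12$ suitable times, and let these vary in a small closed ball $\mathcal T_k$. We can arrange that all resulting paths are admissible and that the endpoint map $\Theta_k:\mathcal T_k\to\R^{12}$ is an embedding which sends the center to $P_k$. By the homotopy invariance of the degree, there are $\eps_*>0$ and open balls $\mathcal B_k\ni P_k$, with $S\ne0$ on $\overline{\mathcal B}_k$, such that
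\begin{equation}\label{e:degree}
\Theta:\mathcal T_k\to\R^{12}\text{ continuous},\quad\|\Theta-\Theta_k\|_\infty<\eps_*\quad\Longrightarrow\quad\overline{\mathcal B}_k\subset\Theta(\mathcal T_k).
\end{equation}
We now choose small positive parameters in the order $\psi,\mu,\eps,\eps',s,\delta_0,\delta$. Each is taken so small that the strict inequalities obtained before are preserved. This is possible because they involve continuous functions on compact sets. Perturbed jets keep their names and, unless stated otherwise, their marks.

\subsection{Step 1: perturbing $H_q$ and $B_q$}
So far Lemma \ref{l:flat} does not apply to $J_{p_q},B_q,H_q$, because its parameter $\psi$ vanishes. Keeping $X^q$ and $c(H_q)$, we replace $Y_{H_q}$ by the nearby solution $Y$ of
\begin{equation}\label{e:psi}
\det(Y-D\omega_p)=0\ \text{ for both exits $p$ of $q$},\qquad (X^q-X_{B_q})^T(Y-D\omega_{p_q})=-\psi\,\eta_q\otimes\eta_q^\perp .
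\end{equation}
Since $X^q-X_{B_q}$ is a nonzero multiple of $a_0\otimes\eta_q$, these are four scalar equations. For $\psi=0$ they are solved by $Y=D\omega^q(X^q)$. The span of their gradients there is generated by $(-p,q)$ for the two exits, and by
\[
2a_0\otimes\xi_0=(p_q,-q),\qquad 2a_0\otimes\xi_0^\perp=(-ip_q,-iq).
\]
These four vectors are independent, because three distinct points of $\mathcal P$ are not collinear. So the implicit function theorem applies.

Keeping $X_{B_q}$ and $c(B_q)$, we redefine $Y_{B_q}$ by $(Y_{B_q}-D\omega_{p_q})\xi_q=0$ and $(Y_{B_q}-Y)\eta_q=0$. By \eqref{e:conn} with $\omega=\omega_{p_q}$, and the trace of the last equation in \eqref{e:psi}, the jet $B_q$ is still connected to $J_{p_q}$ and $H_q$ in directions $\xi_q$ and $\eta_q$. The matrix $(X^q-X_{B_q})^T(Y_{B_q}-D\omega_{p_q})$ annihilates $\xi_q$ and $\eta_q$, so it is zero. Together with \eqref{e:tie} and \eqref{e:psi}, this shows that Lemma \ref{l:flat} applies to $J_{p_q},B_q,H_q$ for small $\psi>0$. We denote the state it provides by $\widehat W_q(W,H)$.

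The forms $\sigma_q$ are unchanged, and $C_q$ depends continuously on $\psi$. For small $\psi$ the paths thus remain in a fixed compact set on which $(Y,S)\in\mathcal N_p$, and their endpoint maps are $\eps_*/2$-close to $\Theta_k$. For an exit $p$ of $q$, let $\xi_{pq}$ be the unit vector near $\xi_0$ in the kernel of $Y_{H_q}-D\omega_p$. By \eqref{e:conn} and \eqref{e:tie},
\begin{equation}\label{e:plane1}
j_{\omega_p}(X)-H_q\in\Pi_{\xi_{pq}}\qquad\text{for all }X\in X^q+\R^2\otimes\xi_{pq}.
\end{equation}

\subsection{Step 2: the set $U$ and the chains}
For each $p$ use the rescaled coordinates
\[
\chi_p(W)=\Big(\frac{X_W-X_p}\mu,\ \frac{y_{\omega_p}(W)}\mu,\ \frac{S(W)}\mu,\ \frac{e_{\omega_p}(W)}{\mu^2}\Big),
\]
and define
\[
U=\bigcup_{p\in\mathcal P}\ \bigcup_{k\in\mathcal E_p}\chi_p^{-1}(\mathcal B_k).
\]
This set is bounded and open, and $S\ne0$ on $\overline U$. For small $\mu$ it contains the states
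\[
W_k=\chi_p^{-1}\big(X_k,\ Y_k,\ S_k+\mu e_k(2\zeta_{pk}\otimes\zeta_{pk}-\id),\ e_k\big).
\]
By \eqref{e:conn} and Lemma \ref{l:conf}(b),
\begin{equation}\label{e:plane2}
W_k-j_{\omega_p}(X)\in\Pi_{\zeta_{pk}}\qquad\text{for all }X\in X_p+\mu X_k+\R^2\otimes\zeta_{pk}.
\end{equation}
We redefine $V_{pk}$ as the jet of $\omega_p$ at the intersection of the planes in \eqref{e:plane1} (with $q=k$) and \eqref{e:plane2}. It tends to the original $V_{pk}$ as $\psi,\mu\to0$. We also set
\[
A_k=j_{\omega_p}(X_p+\mu X_k^*),\qquad\omega_{A_k}=\omega_p .
\]
This jet is close to $J_p$ and is connected to $W_{k'}$.

Each path with times in $\mathcal T_k$ now gives a \emph{chain} of states. The chain starts at $\frac12(A_k+W_{k'})$, and a step $\Phi_q^t$ is replaced by
\begin{equation}\label{e:step}
W\longmapsto(1-\mu t)W+\mu t\,\widehat W_q(W,H_q).
\end{equation}
If $\chi_p(W)$ stays bounded, then $\widehat W_q(W,H_q)=B_q+O(\mu)$. By Lemma \ref{l:conn} and \eqref{e:eJB}, the map \eqref{e:step}, read in the coordinates $\chi_p$, converges locally uniformly to $\Phi_q^t$ as $\mu\to0$. So for small $\mu$:
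\begin{equation}\label{e:close}
\text{the endpoint maps of the chains, read in $\chi_p$, are at distance $<\eps_*$ from $\Theta_k$.}
\end{equation}

Let $\mathcal F_q$ be the compact set of jets $B$ that Lemma \ref{l:flat} produces in the steps with index $q$ of all these chains. Give them the mark $d_{B_q}$. Below, $c_1$ and $c_2$ denote positive constants independent of $\psi$ and $\mu$, and $\mu$ is small depending on $\psi$. Let $p=p_q$. Admissibility, \eqref{e:rho} and \eqref{e:eJB} give
\begin{equation}\label{e:ineq1}
c_1\mu/\psi\le\rho<1,\qquad e_{\omega_p}(B)>0\quad\text{for all }B\in\mathcal F_q .
\end{equation}
As $\mu\to0$ and then $\psi\to0$, the coefficient of $\rho$ in \eqref{e:eBJ} tends to
\[
\vartheta\,\langle\cof(X^q-X_{B_q}),X_p-X_{B_q}\rangle=-\vartheta\det(X_p-X^q)>0 .
\]
All states $W$ of the chains belonging to $p$, and all $A_k$ with $k\in\mathcal E_p$, are within $c_2\mu$ of $J_p$. Hence \eqref{e:eBJ} gives, after changing the constants,
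\begin{equation}\label{e:ineq2}
e_B(A_k)\ge c_1\mu/\psi-c_2\mu>0\qquad\text{for all }B\in\mathcal F_q,\ k\in\mathcal E_p ,
\end{equation}
provided $\psi$ is small. The jets $J_p$ will not be required to lie in $K_{f_0}$: the $A_k$ take their place.

\subsection{Step 3: separating the jets of $\omega_p$}
Let $\pi_k$ be the tangent affine function at $X_{A_k}$ of the strictly convex function $\re(\bar pz_+)-\frac{11}{12}+|X-X_p|^2$. Keeping the base points, we change the marked jets by setting
\[
\omega_{A_k}=\omega_p+\eps\pi_k,\qquad\omega_{V_{pq}}=\omega_p+\eps\det(\,\cdot-X_{V_{pq}}).
\]
Only the mark of $V_{pq}$ changes. If two of the $A_k$ have the same base point, they coincide and are counted once. We translate the starting state of the $k$th chain together with $A_k$. For small $\eps$ it is still the midpoint of a connection between $A_k$ and a point of $U$. We update the sets $\mathcal F_q$ accordingly.

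Let $A,A'$ denote jets of the form $A_k$, and $V=V_{pq}$, all with the same $p$. Strict convexity gives $e_A(A')>0$ for $A\ne A'$. On bounded sets $\pi_k=\re(\bar pz_+)-\frac{11}{12}+O(\mu)$, and $\det(X_A-X_V)=O(\mu)$ by the definition of $V$. So Lemma \ref{l:conf}(e) and \eqref{e:tie} show that
\[
e_A(V),\quad e_V(A),\quad e_A(H_{q'})\ \ (q'\in\mathcal Q),\qquad e_V(V_{pq'}),\quad e_V(H_{q'})\ \ (q'\ne q)
\]
are all positive.

Combine this with Lemma \ref{l:conf}(d), \eqref{e:ineq1} and \eqref{e:ineq2}. Among the jets $A_k$, $V_{pq}$, $H_q$ and those of the sets $\mathcal F_q$, the separation inequality now holds for every ordered pair of distinct jets, with three exceptions:
\begin{itemize}
\item the pairs formed by $H_q$ and $V_{pq}$;
\item the pairs formed by $H_q$ and a jet of $\mathcal F_q$;
\item pairs within one set $\mathcal F_q$.
\end{itemize}
Choose a small compact neighborhood $\mathcal F_q^+$ of $\mathcal F_q$ in the set of jets, marked by $d_{B_q}$, such that the same is true with $\mathcal F_q^+$ in place of $\mathcal F_q$.

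\subsection{Step 4: removing the connections at $H_q$}
Fix $q$, and let $V_1,V_2$ be the two jets $V_{pq}$. By \eqref{e:plane1}, \eqref{e:plane2} and Lemma \ref{l:conf}(c), Lemma \ref{l:exit} applies to $H_q$, $V_i$ and $U$. Use it with accuracy $\eps'$, and replace $V_i$ by the resulting jets $V_{i,\pm}$. This removes the first exception. Let $F_1,F_2$ be the maps given by the lemma, and put
\[
\mathcal A=\{\text{all the jets }A_k,\ H_q,\ V_{i,\pm}\}.
\]
This is a finite separated family. For $\tau\in(0,1)$ and small $s$, the states
\[
W=H_q+s\tau\big(F_1(H_q)-H_q\big),\qquad\widetilde H_q=W+s(1-\tau)\big(F_2(W)-W\big)
\]
are generated by $(\mathcal A,U)$, by (G2) and (G1) respectively.

In this step $\Sigma_i,\tau_i,\nu$ are the unperturbed quantities of Lemma \ref{l:conf}(c), and $\nu_-<\nu<\nu_+$ denotes the inequality stated there. We write $o(1)$ for errors which become small when the parameters $\psi,\mu,\eps,\eps',s$ and the neighborhoods $\mathcal F_q^+$ are small, each depending on the previous ones. The accuracy we need depends only on $\alpha$ and $\vartheta$.

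By \eqref{e:S}, $S(\widetilde H_q)=s(\tau\Sigma_1+(1-\tau)\Sigma_2+o(1))$, uniformly in $\tau$. By the intermediate value theorem we can choose $\tau=\tau_1+o(1)$ so that
\[
S(\widetilde H_q)\eta_q=\tilde\nu\,\eta_q,\qquad\tilde\nu=s(\nu+o(1)).
\]
Let $\widetilde{\mathcal F}_q=\mathcal F_q^+\cap(\widetilde H_q+\Pi_{\eta_q})$, and let $B\in\widetilde{\mathcal F}_q$. By \eqref{e:conn}, $e_B(\widetilde H_q)=\tilde\nu$. Since $e_B$ is affine along connections,
\[
(1-s\tau)\big(1-s(1-\tau)\big)\,e_B(H_q)=s\big(\nu-\nu_-+o(1)\big)>0 .
\]
In the same way $e_{H_q}(\widetilde H_q)=s\,o(1)$ and $y_{H_q}(\widetilde H_q)=s(\sum\tau_iy_{H_q}(V_i)+o(1))$. So \eqref{e:conn} gives
\[
e_{H_q}(B)=e_{H_q}(\widetilde H_q)+\langle y_{H_q}(\widetilde H_q),X_B-X_{\widetilde H_q}\rangle-\tilde\nu=s\big(\nu_+-\nu+o(1)\big)>0 .
\]
This removes the second exception, with $\widetilde{\mathcal F}_q$ in place of $\mathcal F_q$.

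From now on we use $\widetilde H_q$ instead of $H_q$ in \eqref{e:step}. Since $\widetilde H_q\to H_q$ as $s\to0$, for small $s$ the new chains still satisfy \eqref{e:close} and $0<\rho<1$. The jets $B$ they use lie in $\widetilde{\mathcal F}_q$ and in the interior of $\mathcal F_q^+$.

\subsection{Step 5: the integrand}
Regard null Lagrangians as affine functions of $T=(X,d)\in\R^5$. For $A\in\mathcal A$ let
\[
g_A(T)=\omega_A(T)+\delta_0|T-T(X_A)|^2 .
\]
Fix $\delta_0>0$ such that $g_A(T(X_{A'}))<c(A')$ for all $A'\ne A$ in $\mathcal A\cup\bigcup_q\widetilde{\mathcal F}_q$.

Fix $q$ and write $v(X)=(X-X_{\widetilde H_q})\eta_q^\perp\in\R^2$. The jets of $\widetilde{\mathcal F}_q$ are mutually connected in direction $\eta_q$ and have the same mark. By \eqref{e:conn} their null Lagrangians agree on the plane $\{v=0\}$, which contains their base points. Hence
\[
\omega_B=\omega_*+b(B)\cdot v\qquad\text{for }B\in\widetilde{\mathcal F}_q,
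\]
with a fixed null Lagrangian $\omega_*$ and a continuous map $b:\widetilde{\mathcal F}_q\to\R^2$. Consider the set of $b\in\R^2$ such that
\[
(\omega_*+b\cdot v)(X_{A'})<c(A')\qquad\text{for all }A'\in\mathcal A\cup\bigcup_{q'\ne q}\widetilde{\mathcal F}_{q'} .
\]
It is open and convex, and by Steps 3 and 4 it contains $b(\widetilde{\mathcal F}_q)$. So it contains a convex polygon, with vertices $b_1,\dots,b_N$, whose interior contains $b(\widetilde{\mathcal F}_q)$. The function $\varphi(v)=\log\sum_je^{b_j\cdot v}$ is smooth and convex, and $D\varphi$ is a diffeomorphism from $\R^2$ onto the interior of the polygon. Put
\[
g_q(T)=\omega_*(T)+\delta\,\varphi\big(v(X)/\delta\big)+\delta|T|^2 .
\]
As $\delta\to0$, this converges locally uniformly to $\omega_*+\max_jb_j\cdot v$.

Consequently there are $\delta_1>0$ and neighborhoods of the points $T(X_A)$ and of the sets $\{T(X_B):B\in\widetilde{\mathcal F}_q\}$, all independent of small $\delta$, on which the corresponding function $g_A$ or $g_q$ exceeds all the others by more than $2\delta_1$. Let $M$ be the convolution of $(t_i)\mapsto\max_it_i$ with an even nonnegative mollifier supported in $\{|t_i|\le\delta_1\text{ for all }i\}$. Define
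\[
g=M\big((g_A)_{A\in\mathcal A},(g_q)_{q\in\mathcal Q}\big),\qquad f_0(X)=g(X,\det X).
\]
The function $M$ is smooth, convex and nondecreasing in each variable, and it commutes with adding the same number to all variables. Thus $g$ is smooth and $g-\min\{\delta,\delta_0\}|T|^2$ is convex. On the neighborhoods above $g$ equals $g_A$, respectively $g_q$. In particular $\mathcal A\subset K_{f_0}$. Let $D$ be a large ball containing all the base points involved.

\subsection{Step 6: conclusion}
Let $D_0\subset D$ be a neighborhood of $\{X_A:A\in\mathcal A\}$ on which $f_0$ does not depend on $\delta$. Each $\widetilde H_q$ is generated by $(j_{f_0}(D_0),U)$. By Lemma \ref{l:open}, so are all states in a neighborhood $\mathcal O_q$ of $\widetilde H_q$, which is independent of $\delta$.

For $B\in\widetilde{\mathcal F}_q$ put
\[
B^\delta=j_{f_0}\Big(X_B+\delta\,(D\varphi)^{-1}(b(B))\otimes\eta_q^\perp\Big).
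\]
This jet depends continuously on $B$. By the formula for $g_q$, it converges to $B$ uniformly as $\delta\to0$.

We modify the chains one last time. In each step, Lemma \ref{l:flat} provides $B$, $\rho$, $\xi'$ and $\widehat W=(1-\rho)B+\rho\widetilde H_q$. We replace $\widehat W$ by the intersection point $\widehat W^\delta$ of $W+\Pi_{\xi'}$ and $B^\delta+\Pi_{\eta_q}$. By induction on the steps, the modified chains are well defined for small $\delta$, continuous in the times, and converge uniformly to those of Step 4. In particular \eqref{e:close} holds. Write
\[
\widehat W^\delta=(1-\rho)B^\delta+\rho H^\delta .
\]
Then $H^\delta$ is connected to $B^\delta$. Since $\rho$ stays in a compact subset of $(0,1)$, we have $H^\delta\to\widetilde H_q$ uniformly. Fix $\delta$ so small that always $H^\delta\in\mathcal O_q$.

By (G2), every $\widehat W^\delta$ is generated by $(j_{f_0}(D),U)$. The starting state of each chain is generated with mass $\frac12$. By (G1), the endpoint of each chain is generated with positive mass. By \eqref{e:degree} and \eqref{e:close}, these endpoints cover $\overline U$. Proposition \ref{p:crit} now gives Theorem \ref{t:main}.\qed

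\section{Higher dimensions and stationary varifolds}\label{s:cor}

\subsection{Proof of Corollary \ref{c:dim}}
Let $X'$ be the upper left $2\times2$ block of $X\in\R^{n\times m}$. Let $F(X)$ be $f_0(X')$ plus the sum of the squares of all minors of $X$, of all orders, which are not minors of $X'$. Then $F$ is smooth and uniformly polyconvex. Let $u$ be given by Theorem \ref{t:main} for $f_0$, and put $\tilde u(x)=(u(x_1,x_2),0)$ on $\Omega\times(0,1)^{m-2}$. The additional minors vanish on $D\tilde u$. So, with $(X,Y,Z)=j_{f_0}(Du)$,
\[
DF(D\tilde u)=\diag(Y,0),\qquad D\tilde u^TDF(D\tilde u)-F(D\tilde u)\id=\diag\big(Z,-f_0(Du)\id_{m-2}\big).
\]
Both fields depend only on $x_1,x_2$, and hence are divergence free.\qed

\subsection{Proof of Corollary \ref{c:var}}
Identify $\Lambda_2\R^4$ with $\R\times\R^5$ so that $(e_1,Xe_1)\wedge(e_2,Xe_2)$ corresponds to $(1,T(X))$. Let $\mathcal B\subset\R^5$ be a closed ball containing $T(\overline D)$ in its interior. For a large constant $C$, the seminorm
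\[
\Psi_0(t,T)=\max_{T_0\in\mathcal B}\big|t\,(C+g(T_0))+Dg(T_0)\cdot(T-tT_0)\big|
\]
satisfies $\Psi_0(1,T)=C+g(T)$ on $\mathcal B$. Every seminorm is a locally uniform limit of norms $\Psi$ which are smooth away from the origin and whose Hessian is positive in all nonradial directions. To see this, average it over linear maps close to the identity and add a small multiple of the Euclidean norm. Such norms are elliptic integrands \cite[5.1.2]{Fed}.

By convexity, $\Psi(1,\cdot)$ converges to $C+g$ in $C^1$ near $T(\overline D)$. The function $f(X)=\Psi(1,T(X))-C$ is Legendre--Hadamard. So for a suitable $\Psi$, Theorem \ref{t:main} provides a nowhere $C^1$ Lipschitz map $u$ which is stationary for $f$, and hence for $\Psi(1,T(\cdot))$. By \cite[Proposition 6.8]{DDKT}, a Lipschitz map is stationary for the latter integrand if and only if its graph is a $\Psi$-stationary varifold in $\Omega\times\R^2$. If the graph were a $C^1$ submanifold near a point, its tangent planes would be graphs by the Lipschitz bound, and $u$ would be $C^1$ there.\qed

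\medskip
At almost every point this varifold has density one, and its tilt excess tends to zero at small scales. So no $\eps$-regularity theorem of Allard's type holds for $\Psi$.

\section{Some open questions}\label{s:q}

Our proof uses an open set of states. If $f(QX)=f(X)$ for all rotations $Q$, then $XY^T$ is symmetric on $K_f$ and on the hulls of its compact subsets, which therefore have empty interior. The construction does not apply to such integrands as it stands.

\begin{Q}
Is there a smooth, uniformly polyconvex, frame indifferent integrand on $\R^{2\times2}$ with a nowhere $C^1$ Lipschitz stationary point?
\end{Q}

Only finitely many points of $K_f$ are needed for Theorem \ref{t:main}(i), by the proof of Lemma \ref{l:open} and compactness. The construction of exact solutions applies that lemma at ever smaller scales.

\begin{Q}
Can a nonaffine stationary point of a strictly polyconvex integrand on $\R^{2\times2}$, defined on a disk, have a gradient which takes only finitely many values?
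\end{Q}

\begin{thebibliography}{99}

\bibitem{All} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. (2) \textbf{95} (1972), 417--491.

\bibitem{DDKT} C.~De Lellis, G.~De Philippis, B.~Kirchheim and R.~Tione, \emph{Geometric measure theory and differential inclusions}, Ann. Fac. Sci. Toulouse Math. (6) \textbf{30} (2021), 899--960; arXiv:1910.00335.

\bibitem{DFT} A.~De Rosa, B.~Firester and R.~Tsiamis, \emph{Regularity of varifolds with bounded anisotropic first variation}, arXiv:2609.20459.

\bibitem{DRT} A.~De Rosa and R.~Tione, \emph{Regularity for graphs with bounded anisotropic mean curvature}, Invent. Math. \textbf{230} (2022), 463--507.

\bibitem{Ev} L.~C. Evans, \emph{Quasiconvexity and partial regularity in the calculus of variations}, Arch. Rational Mech. Anal. \textbf{95} (1986), 227--252.

\bibitem{Fed} H.~Federer, \emph{Geometric measure theory}, Springer, 1969.

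\bibitem{GT1} A.~Guerra and R.~Tione, \emph{Stationary points of conformally invariant polyconvex energies}, arXiv:2606.10586.

\bibitem{GT2} A.~Guerra and R.~Tione, \emph{A singular minimizer of a smooth strongly polyconvex functional in two dimensions}, arXiv:2609.32404.

\bibitem{HT} J.~Hirsch and R.~Tione, \emph{On the constancy theorem for anisotropic energies through differential inclusions}, Calc. Var. Partial Differential Equations \textbf{60} (2021); arXiv:2010.14846.

\bibitem{MS} S.~M\"uller and V.~\v Sver\'ak, \emph{Convex integration for Lipschitz mappings and counterexamples to regularity}, Ann. of Math. (2) \textbf{157} (2003), 715--742.

\bibitem{Sz} L.~Sz\'ekelyhidi, Jr., \emph{The regularity of critical points of polyconvex functionals}, Arch. Ration. Mech. Anal. \textbf{172} (2004), 133--152.

\bibitem{Ti} R.~Tione, \emph{Minimal graphs and differential inclusions}, Comm. Partial Differential Equations \textbf{46} (2021); arXiv:2002.02157.

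\end{thebibliography}

\end{document}
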